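\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\mper}{mper}
\DeclareMathOperator{\diag}{diag}
\newcommand{\norm}[1]{\left\|#1\right\|}

\title[Singular values and random assignments]{Singular values of Gaussian matrices and random assignments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an exact formula for the mean singular value distribution of a complex Gaussian matrix with independent centered entries and an arbitrary variance profile. It expresses this distribution through the optimal matching in a random assignment problem on the same bipartite graph. The same problem determines the expected logarithm of the Barvinok--Godsil-Gutman permanent estimator, and the law of the moduli of the solution of a linear system. We use this correspondence to show that Gaussian matrices supported on good expanders, even of bounded degree, obey the same bounds on small singular values as a full Gaussian matrix.
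\end{abstract}
\maketitle

\section{Introduction}

To an $n\times n$ matrix $A$ with non-negative entries one can attach the two numbers
\[
\per(A)=\sum_{\varphi\in\mathcal S_n}\prod_{i=1}^n a_{i,\varphi(i)},
\qquad
\mper(A)=\max_{\varphi\in\mathcal S_n}\prod_{i=1}^n a_{i,\varphi(i)}.
\]
The first is $\#P$-hard to evaluate. The second is the value of an assignment problem, and can be found in polynomial time.

Let $W$ be the matrix with entries $\sqrt{a_{i,j}}\,g_{i,j}$, where the $g_{i,j}$ are independent standard complex Gaussian variables, $\E|g_{i,j}|^2=1$. We call $A$ the variance profile of $W$. An observation of Godsil and Gutman \cite{GG} gives
\begin{equation}\label{eq:GG}
\E|\det W|^2=\per(A),\qquad
\E\det(I+W^*W)=\sum_M\prod_{(i,j)\in M}a_{i,j},
\end{equation}
where $M$ runs over all matchings, of any size, between rows and columns. Barvinok \cite{Bar} showed that a single sample of $|\det W|^2$ estimates the permanent within a simply exponential factor.

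The typical size of this estimator is governed by the mean of its logarithm, and hence by the small singular values of $W$. For real Gaussian entries, both were studied in \cite{FRZ,CV} for profiles bounded above and below. Rudelson and Zeitouni \cite{RZ} treated broadly connected profiles, a class of dense expanders, for which they bounded the smallest and the intermediate singular values at the correct scale.

Algorithms for the permanent have since advanced by other means, see \cite{CGVY,KLM}. The underlying questions about $W$, however, are understood only under restrictions on the profile. For the mean spectral distribution there are exact results for special profiles, such as the constant one, and asymptotic results when all variances are small \cite{HLN,AEK}. The log-determinant of the corresponding free model is computed in \cite{MS}.

Our first main result holds for every profile and has no error term. It says that inserting a logarithm in \eqref{eq:GG} turns the sum over matchings into a maximum. Throughout the paper, $\xi_{i,j},u_i,v_j$ are independent exponential variables of mean $1$.

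\begin{theorem}\label{th:main}
For any $n\times m$ matrix $A$ with non-negative entries,
\begin{equation}\label{eq:main}
\E\log\det(I+W^*W)=\E\max_M\sum_{(i,j)\in M}\log\frac{a_{i,j}\,u_iv_j}{\xi_{i,j}}.
\end{equation}
\end{theorem}

Let $s_1\ge s_2\ge\dots$ be the singular values of $W$. For $\eta>0$, let $M_\eta$ be the almost surely unique matching which attains the maximum in \eqref{eq:main} for the profile $A/\eta^2$. Differentiation in $\eta$ gives the Stieltjes transform of the mean distribution of the $s_k^2$, which determines that distribution.

\begin{corollary}\label{cor:stieltjes}
For any profile and any $\eta>0$,
\[
\E\sum_k\frac{s_k^2}{s_k^2+\eta^2}=\E|M_\eta|.
\]
\end{corollary}

The limit $\eta\to0$ identifies the permanent estimator. Let $X$ be the matrix with entries $a_{i,j}/\xi_{i,j}$, and let $\gamma$ be Euler's constant.

\begin{corollary}\label{cor:estimator}
If $A$ is $n\times n$ and $\per(A)>0$, then
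\[
\E\log|\det W|^2=\E\log\mper(X)-2\gamma n.
\]
Both logarithms have variance at most $\pi^2n/6$.
\end{corollary}

Thus, on every input, the determinant estimator agrees with $e^{-2\gamma n}\mper(X)$ up to a factor $e^{O(\sqrt n)}$ in probability.

Our second main result concerns invertibility. The methods of \cite{RZ} were extended to other entry distributions and dense profiles in \cite{Cook,LTV}. For sparse matrices with i.i.d.\ entries, the bounds of \cite{BR} require order $\log n$ non-zero entries per row. For prescribed sparse profiles, the general estimates of \cite{Tik} concern shifted matrices and are much smaller than any power of $n$; see \cite{HS} for recent progress on the related circular law. To our knowledge, the estimates below were not known for any family of graphs of bounded degree.

\begin{theorem}\label{th:expander}
There are absolute constants $d_0,C,c>0$ with the following property. Let $d_0\le d\le n$. Let $A$ be a doubly stochastic $n\times n$ matrix with at most $d$ non-zero entries in each row and column, and assume that its second singular value is at most $\log^{-3}d$. Then for all $t>0$,
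\begin{align}
\P(s_n\le t/n)&\le Ct^2+Ce^{-cn},\label{eq:smallest}\\
\E\,|\{k: s_k\le t\}|&\le Cnt+Ce^{-cn}.\label{eq:wegner}
\end{align}
Moreover, if $z=W^{-1}g$, where $g$ is an independent standard complex Gaussian vector, then
\begin{equation}\label{eq:deloc}
\P\Big(\frac1n\sum_j|z_j|^2>t\prod_j|z_j|^{2/n}\Big)\le \frac Ct+Ce^{-cn}.
\end{equation}
\end{theorem}

The theorem applies to the normalized biadjacency matrix of every bipartite Ramanujan graph of degree $d\ge d_0$, with constants that do not depend on $d$. The main terms in \eqref{eq:smallest} and \eqref{eq:wegner} cannot be improved: for the constant profile, $\P(s_n\le t/n)=1-e^{-t^2}$ \cite{Ed}, and the singular values follow the quarter-circle law. Estimate \eqref{eq:deloc} is a form of delocalization. It implies that most coordinates of $z$ are of order $\norm z_2/\sqrt n$.

All our results are for centered complex Gaussian entries. Identity \eqref{eq:main} fails for real entries already when $n=m=1$. Theorem \ref{th:expander} therefore does not contain the results of \cite{RZ}, which also allow weaker expansion in the dense case. We do not prove a matching upper bound on $s_n$ for each individual expander, and our value of $d_0$ is very large.

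Several ingredients have precedents. Maxima of randomly weighted sums were used to bound partition functions in \cite{BS}, and in \cite{HJ} with the Gumbel weights that appear here. The density computation in Section \ref{sec:trees} is of Kac--Rice type, as in \cite{EK}. Spanning trees of tight constraints are a standard feature of the assignment problem and of the tropical Cramer's rule \cite{RST}. On a heuristic level, low-energy states of bipartite hopping models were related to optimal defects in random dimer coverings in \cite{MDH}. We have not found the exact correspondence in the literature.

Section \ref{sec:def} states the identities in law behind Theorem \ref{th:main}, and the singular value bounds that they give for a general profile. Section \ref{sec:trees} proves the basic identity by computing both sides as sums over spanning trees. Theorem \ref{th:main} is derived in Section \ref{sec:logdet}, and the general bounds in Section \ref{sec:sv}. Section \ref{sec:exp} studies the assignment problem on expanders, and Section \ref{sec:app} completes the proofs of the results stated above.

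\section{Definitions and results}\label{sec:def}

We write $[n]=\{1,\dots,n\}$. The letters $C,c$ denote positive absolute constants, which may change between occurrences. We will often use the fact that, for deterministic $b_j\ge0$ and independent standard exponential variables $\zeta_j,\zeta$,
\begin{equation}\label{eq:maxstable}
\max_j \frac{b_j}{\zeta_j}\ \overset{d}{=}\ \frac{\sum_jb_j}{\zeta}.
\end{equation}
Recall also that $\E\log\zeta=-\gamma$ and $\operatorname{Var}(\log\zeta)=\pi^2/6$.

A row or a column is \emph{free} in a matching if the matching does not cover it. For an $n\times m$ profile $A$ and $\eta>0$, put
\[
Z_\eta=\max_M\ \prod_{(i,j)\in M}\frac{a_{i,j}}{\xi_{i,j}}\ \prod_{i\text{ free}}\frac{\eta}{u_i}\ \prod_{j\text{ free}}\frac{\eta}{v_j}.
\]
The maximum is attained at $M_\eta$. Let $Z_\eta^{(j)}$ be the same quantity after column $j$ has been deleted.

\begin{theorem}\label{th:resolvent}
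Conditionally on $W$, let $z$ be a centered, circularly symmetric complex Gaussian vector with covariance $(\eta^2I+W^*W)^{-1}$. Then
\[
\big(|z_j|^2\big)_{j\in[m]}\ \overset{d}{=}\ \Big(\frac{Z_\eta^{(j)}}{\eta Z_\eta}\Big)_{j\in[m]}.
\]
\end{theorem}

In the rest of this section $A$ is $n\times n$ and $\per(A)>0$, so $W$ is almost surely invertible. Let $X^{i,j}$ be the matrix $X$ without row $i$ and column $j$, and define
\[
R_j=\max_{i\in[n]}\frac{\mper(X^{i,j})}{u_i\,\mper(X)}.
\]
This is Cramer's rule with every sum replaced by a maximum.

\begin{theorem}\label{th:cramer}
The vectors $(|(W^{-1}g)_j|^2)_{j\in[n]}$ and $(R_j)_{j\in[n]}$ have the same law. Consequently, for all $b,t>0$,
\[
\P\big(\norm{W^{-1}}_{HS}^2\ge bt\big)-\frac eb\le\P\Big(\sum_jR_j\ge t\Big)\le\P\big(\norm{W^{-1}}_{HS}^2\ge t/b\big)+\frac1b.
\]
\end{theorem}

So the assignment problem determines the order of magnitude of $\norm{W^{-1}}_{HS}$ for every profile. To estimate it we use the dual variables.

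\begin{definition}
A \emph{dual pair} consists of vectors $x,y\in(0,\infty)^n$ such that
\[
a_{i,j}x_iy_j\le\xi_{i,j}\quad\text{for all } i,j,
\]
with equality for all the pairs $(i,\varphi(i))$ of some permutation $\varphi$. We set $\Xi=\inf\norm x_1\norm y_1$, where the infimum is over all dual pairs.
\end{definition}

Dual pairs exist by linear programming duality. For any of them,
\begin{equation}\label{eq:dual}
\mper(X)=\prod_ix_i^{-1}\prod_jy_j^{-1},\qquad \mper(X^{i,j})\le x_iy_j\mper(X).
\end{equation}
In particular, $\varphi$ is the almost surely unique permutation attaining $\mper(X)$. If $(x,y)$ is a dual pair, then so is $(bx,y/b)$ for $b>0$.

\begin{theorem}\label{th:general}
For any $t>0$,
\[
\P(s_n\le t)\le e\,\E\min(1,t^2\Xi),\qquad
\E|\{k:s_k\le t\}|\le2\,\E\min(n,et\sqrt\Xi).
\]
\end{theorem}

The remaining input to Theorem \ref{th:expander} involves no linear algebra.

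\begin{theorem}\label{th:dual}
Let $A$ satisfy the assumptions of Theorem \ref{th:expander}. There are an event $\mathcal G$ and a random variable $\Theta\ge0$, both determined by $(\xi_{i,j})$, such that $\P(\mathcal G^c)\le Ce^{-cn}$, $\E\Theta\le C$, and on $\mathcal G$ every dual pair satisfies
\[
\norm x_1\norm y_1\le\Theta n^2.
\]
\end{theorem}

\section{Spanning trees}\label{sec:trees}

In this section we prove Theorem \ref{th:resolvent}. Replacing $A$ by $A/\eta^2$ multiplies $Z_1$ by a power of $\eta$ and turns it into $Z_\eta$:
\begin{equation}\label{eq:scaling}
Z_1(A/\eta^2)=\eta^{-n-m}Z_\eta(A).
\end{equation}
This reduces the theorem to the case $\eta=1$, which we now assume.

Introduce an auxiliary column $0$, with $a_{i,0}=1$ and $\xi_{i,0}=u_i$. For $r\in(0,\infty)^m$, put $r_0=1$ and
\[
b_{i,j}=a_{i,j}r_j,\qquad \sigma_i=\sum_{j=0}^mb_{i,j}.
\]
A \emph{tree} $T$ consists of sets $I\subset[n]$ and $J\subset[m]$, and a two-element set $\{j_i,k_i\}\subset\{0,\dots,m\}$ for each $i\in I$. We require that the multigraph with edges $\{j_i,k_i\}$, $i\in I$, and $\{0,j\}$, $j\in J$, be a spanning tree on $\{0,\dots,m\}$. Define
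\[
p_T(r)=e^{-\sum_{j=1}^m r_j}\prod_{j\in J}r_j\prod_{i\in I}\frac{b_{i,j_i}b_{i,k_i}}{\sigma_i^2}\prod_{i\notin I}\frac1{\sigma_i}.
\]
Let $e_1,\dots,e_m$ be the standard basis and $e_0=0$. Recall that $m$ vectors of the form $e_j-e_k$ have determinant $\pm1$ if the corresponding edges form a spanning tree, and $0$ otherwise.

\begin{lemma}\label{l:gauss}
The vector $(|z_j|^2)$ has density $\sum_Tp_T(r)$ with respect to $\prod_jdr_j/r_j$.
\end{lemma}

\begin{proof}
Fix $\zeta\in\mathbb C^m$ with non-zero coordinates, and set $r_j=|\zeta_j|^2$ and $Y=W\diag(\zeta)$. The density of $z$ at $\zeta$ equals
\begin{multline}\label{eq:density}
\pi^{-m}\,\E\Big[\det(I+W^*W)\,e^{-\norm\zeta_2^2-\norm{W\zeta}_2^2}\Big]\\
=\frac{e^{-\sum_jr_j}}{\pi^m\prod_jr_j}\ \E\Big[\det\big(\diag(r)+Y^*Y\big)\prod_ie^{-|\sum_jY_{i,j}|^2}\Big].
\end{multline}
The entries $Y_{i,j}$ are independent complex Gaussian variables of variance $b_{i,j}$. The $i$-th exponential factor therefore has expectation $1/\sigma_i$. Tilt the law of $Y$ by these factors. The rows remain independent and centered complex Gaussian, and the covariance of row $i$ becomes
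\[
\Big(b_{i,j}\delta_{j,k}-\frac{b_{i,j}b_{i,k}}{\sigma_i}\Big)_{j,k\in[m]}
=\sum_{0\le j<k\le m}\frac{b_{i,j}b_{i,k}}{\sigma_i}(e_j-e_k)(e_j-e_k)^T.
\]
Under the tilted law we may thus write this row as
\[
Y_i=\sum_{0\le j<k\le m}\sqrt{b_{i,j}b_{i,k}/\sigma_i}\ g_{i,j,k}\,(e_j-e_k),
\]
with independent standard complex Gaussian variables $g_{i,j,k}$.

By the Cauchy--Binet formula, the determinant in \eqref{eq:density} is the sum, over $|I|+|J|=m$, of the squared moduli of the determinants with rows $Y_i$, $i\in I$, and $\sqrt{r_j}\,e_j$, $j\in J$. Expand each of these by multilinearity. Distinct monomials in the $g_{i,j,k}$ are orthogonal, so the tilted expectation of the determinant is
\[
\sum_T\prod_{j\in J}r_j\prod_{i\in I}\frac{b_{i,j_i}b_{i,k_i}}{\sigma_i}.
\]
Hence \eqref{eq:density} equals $\pi^{-m}\sum_Tp_T(r)/\prod_jr_j$. Integration over the arguments of the $\zeta_j$ finishes the proof.
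\end{proof}

We turn to the assignment problem. For a tree $T$, let $\Omega_T$ be the event that there exist $\mu\in(0,\infty)^n$ and $r\in(0,\infty)^m$ with
\begin{equation}\label{eq:constraints}
\xi_{i,j}\ge a_{i,j}\mu_ir_j\quad(i\in[n],\ 0\le j\le m),\qquad v_j\ge r_j\quad(j\in[m]),
\end{equation}
where equality holds in exactly the following cases: for $(i,j_i)$ and $(i,k_i)$ if $i\in I$; for $(i,0)$ if $i\notin I$; and for $v_j$ if $j\in J$.

\begin{lemma}\label{l:tight}
On $\Omega_T$ we have $r_l=Z_1^{(l)}/Z_1$ for all $l\in[m]$, and equality holds in \eqref{eq:constraints} along an optimal matching. The events $\Omega_T$ are disjoint.
\end{lemma}

\begin{proof}
Write $Z_1^{(0)}=Z_1$ and fix $l\in\{0,\dots,m\}$. By \eqref{eq:constraints}, a matched pair $(i,j)$ has weight at most $1/(\mu_ir_j)$, a free row at most $1/\mu_i$, and a free column at most $1/r_j$. Therefore
\begin{equation}\label{eq:upper}
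Z_1^{(l)}\le r_l\prod_i\mu_i^{-1}\prod_jr_j^{-1}.
\end{equation}

Root the tree at $l$, and assign each edge to its endpoint farther from the root. Every vertex other than $l$ receives exactly one edge. Match each row $i\in I$ to the vertex which received its edge, leaving the row free if that vertex is $0$. Leave the rows outside $I$ free. A column $j\ne l$ which is still free has received its own edge $\{0,j\}$, so it belongs to $J$. This matching uses only constraints which hold with equality, and hence \eqref{eq:upper} is an equality.

Dividing by the case $l=0$ gives the formula for $r_l$. Since $\mu_i=\min_j\xi_{i,j}/(a_{i,j}r_j)$, the data determine $r$ and $\mu$. They therefore determine the set of equalities in \eqref{eq:constraints}, and with it $T$.
\end{proof}

\begin{lemma}\label{l:trop}
For any Borel set $\mathcal B\subset(0,\infty)^m$,
\[
\P(\Omega_T,\ r\in\mathcal B)=\int_{\mathcal B}p_T(r)\prod_j\frac{dr_j}{r_j}.
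\]
\end{lemma}

\begin{proof}
If $T$ uses a zero entry of $A$, both sides vanish. Otherwise, the $n+m$ equalities express the logarithms of $n+m$ of the exponential variables as an affine function of $(\log\mu,\log r)$. This map has determinant $\pm1$. Indeed, subtracting the two equations of each row $i\in I$ leaves the incidence matrix of the tree acting on $\log r$, together with one equation for each $\log\mu_i$.

The logarithm of a standard exponential variable has density $we^{-w}$ at $\log w$, and the variable exceeds $w$ with probability $e^{-w}$. On $\Omega_T$, the density of $(\log\mu,\log r)$ is therefore
\[
e^{-\sum_jr_j}\prod_{j\in J}r_j\ \prod_{i\in I}b_{i,j_i}b_{i,k_i}\mu_i^2e^{-\mu_i\sigma_i}\ \prod_{i\notin I}\mu_ie^{-\mu_i\sigma_i}.
\]
Integrating against $\prod_id\mu_i/\mu_i$ gives $p_T(r)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:resolvent}]
By Lemma \ref{l:gauss}, $\sum_Tp_T$ is a probability density. Lemmas \ref{l:tight} and \ref{l:trop} then show that almost surely exactly one of the events $\Omega_T$ occurs, and that $(Z_1^{(j)}/Z_1)_j$ has this density as well.
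\end{proof}

\section{The logarithm of the determinant}\label{sec:logdet}

\begin{proof}[Proof of Theorem \ref{th:main}]
We show by induction on $n$ that
\begin{equation}\label{eq:induction}
\E\log Z_1=(n+m)\gamma+\E\log\det(I+W^*W).
\end{equation}
For $n=0$ we have $Z_1=\prod_jv_j^{-1}$, and the claim is clear.

For the induction step, let $w$ be the last row of $W$. Let $\tilde W$ and $\tilde Z_1$ refer to the first $n-1$ rows. Put $S=(I+\tilde W^*\tilde W)^{-1}$ and $D=\diag(a_{n,1},\dots,a_{n,m})$. Then
\[
\det(I+W^*W)=\det(I+\tilde W^*\tilde W)\,(1+wSw^*).
\]
Given $\tilde W$, let $z$ be complex Gaussian with covariance $S$. The matrices $D^{1/2}SD^{1/2}$ and $S^{1/2}DS^{1/2}$ have the same eigenvalues, so $wSw^*$ and $z^*Dz$ have the same law. By Theorem \ref{th:resolvent},
\[
\E\log(1+wSw^*)=\E\log\Big(1+\sum_ja_{n,j}r_j\Big),\qquad r_j=\tilde Z_1^{(j)}/\tilde Z_1.
\]
On the other hand, the last row is either free or matched to some column. Hence
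\[
Z_1=\tilde Z_1\max\Big(\frac1{u_n},\ \max_j\frac{a_{n,j}r_j}{\xi_{n,j}}\Big),
\]
and \eqref{eq:maxstable} gives
\[
\E\log Z_1=\E\log\tilde Z_1+\gamma+\E\log\Big(1+\sum_ja_{n,j}r_j\Big).
\]
This proves \eqref{eq:induction}. The maximum in \eqref{eq:main} equals $\log Z_1+\sum_i\log u_i+\sum_j\log v_j$, so the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:stieltjes}]
Apply \eqref{eq:main} to $e^hA$ and differentiate in $h$ at $e^h=\eta^{-2}$. Both integrands are Lipschitz functions of $h$, with constant $n$. The derivative on the right is almost surely $|M_\eta|$.
\end{proof}

\section{Smallest and intermediate singular values}\label{sec:sv}

\begin{proof}[Proof of Theorem \ref{th:cramer}]
Let $\eta\to0$ in Theorem \ref{th:resolvent}. The covariance of $z$ tends to $(W^*W)^{-1}$, which is the conditional covariance of $W^{-1}g$. Also $Z_\eta\to\mper(X)$. After a column is deleted, at least one row must be free, and so
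\[
Z_\eta^{(j)}/\eta\to\max_i\mper(X^{i,j})/u_i.
\]
This proves the identity in law.

Given $W$, we have $\norm{W^{-1}g}_2^2=\sum_ks_k^{-2}\zeta_k$ with independent standard exponential variables $\zeta_k$. Denote the mean $\norm{W^{-1}}_{HS}^2$ of this sum by $Q$. The sum exceeds $bQ$ with probability at most $1/b$. By the exponential Markov inequality, it is below $Q/b$ with probability at most $e\prod_k(1+bs_k^{-2}/Q)^{-1}\le e/b$. The two inequalities follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:general}]
Condition on $(\xi_{i,j})$ and fix a dual pair. By \eqref{eq:dual},
\[
\sum_jR_j\le\norm y_1\max_i\frac{x_i}{u_i}.
\]
By \eqref{eq:maxstable}, the right side exceeds $t^{-2}$ with probability at most $t^2\norm x_1\norm y_1$. Taking the infimum over dual pairs and using Theorem \ref{th:cramer}, we get
\[
\P\big(\norm{W^{-1}g}_2^2\ge t^{-2}\big)\le\E\min(1,t^2\Xi).
\]
As in \cite{SST}, we now project $g$ onto the last left singular vector of $W$. This shows that, given $W$, $\norm{W^{-1}g}_2\ge1/s_n$ with probability at least $1/e$. The first bound follows.

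For the second bound, let $f=n-|M_t|$. The matching $M_t$ has $f$ free rows and $f$ free columns, so
\[
Z_{et}\ge e^{2f}Z_t\ge e^{2f}\mper(X).
\]
On the other hand, any dual pair gives
\[
Z_{et}\le\mper(X)\prod_i\max\Big(1,\frac{etx_i}{u_i}\Big)\prod_j\max\Big(1,\frac{ety_j}{v_j}\Big).
\]
For $b>0$ we have
\[
\E\log\max(1,b/u_i)=\int_0^\infty\P(u_i<be^{-h})\,dh\le b.
\]
Hence the conditional expectation of $2f$ given $(\xi_{i,j})$ is at most $et(\norm x_1+\norm y_1)$. Rescaling the pair so that $\norm x_1=\norm y_1$ and taking the infimum, we obtain $\E f\le\E\min(n,et\sqrt\Xi)$. Finally, by Corollary \ref{cor:stieltjes},
\[
\E|\{k:s_k\le t\}|\le2\,\E\sum_k\frac{t^2}{s_k^2+t^2}=2\,\E f.\qedhere
\]
\end{proof}

\section{Dual pairs on expanders}\label{sec:exp}

We now prove Theorem \ref{th:dual}. A union bound controls the bulk of the coordinates of a dual pair. A column with a large value of $y_j$ forces many other columns to have moderately large values, and expansion turns this into a bound on the tail. The argument fails on a small set of columns near which the weights are atypical. We remove this set by the usual pruning procedure for expanders, and treat it separately.

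Let $\lambda$ be the second singular value of $A$. Since $A$ is doubly stochastic, for non-negative vectors $w,w'$ we have
\begin{equation}\label{eq:spectral}
\begin{gathered}
w^TAw'\ge\frac{\norm w_1\norm{w'}_1}n-\lambda\norm w_2\norm{w'}_2,\\
\norm{Aw}_2^2\le\frac{\norm w_1^2}n+\lambda^2\norm w_2^2.
\end{gathered}
\end{equation}
Set
\begin{gather*}
L=\lceil e^{600}\rceil,\qquad H=\lceil\log^2d\rceil,\qquad K=LH,\qquad \tau=10K,\qquad n_0=\frac n{2K},\\
q=\lceil\log K\rceil+1,\qquad\alpha=\frac q{q-1},\qquad D=4q.
\end{gather*}
Then $K^{\alpha-1}\le e$. We choose $d_0$ so that, for $d\ge d_0$,
\begin{equation}\label{eq:parameters}
\lambda\tau\le1,\quad K\ge4(D+1),\quad 2eK^2e^{-H/88}\le e^{-H/100},\quad H\ge3400\,q\log d.
\end{equation}

\subsection{The bulk}

\begin{lemma}\label{l:bulk}
With probability at least $1-e^{-n}$, every dual pair can be rescaled so that
\begin{equation}\label{eq:bulk}
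\sum_i\min(x_i,\tau)\le5n,\qquad\sum_j\min(y_j,\tau)\le5n.
\end{equation}
\end{lemma}

\begin{proof}
Consider vectors $w,w'$ with integer coordinates in $[0,\tau]$ and with $\norm w_1=\norm{w'}_1=4n$. There are at most $(5e)^{2n}$ such pairs. By \eqref{eq:spectral}, $w^TAw'\ge16n-4\lambda\tau n\ge12n$. The probability that $a_{i,j}w_iw'_j\le\xi_{i,j}$ for all $i,j$ equals $\exp(-w^TAw')$. Hence, with probability at least $1-e^{-n}$, no such pair satisfies these inequalities.

On this event, rescale a dual pair so that the first sum in \eqref{eq:bulk} equals $5n$. If the second sum were at least $5n$, then $x$ and $y$ would dominate vectors $w$ and $w'$ as above, which is impossible.
\end{proof}

\subsection{Defective sets}

Put $\ell_{i,j}=\xi_{i,j}/a_{i,j}\in(0,\infty]$ and $\ell_i=\min_j\ell_{i,j}$. The $\ell_i$ are independent standard exponential variables. Let $\varphi$ be the optimal permutation. For any dual pair, $y_{\varphi(i)}=\ell_{i,\varphi(i)}/x_i$ and $1/x_i\ge y_j/\ell_{i,j}$. Therefore
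\begin{equation}\label{eq:forcing}
y_{\varphi(i)}\ge y_j\,\ell_i/\ell_{i,j}\qquad\text{for all } i,j.
\end{equation}

A \emph{weight} is a non-zero vector $w$, indexed by the columns, with coordinates in $\{0\}\cup\{H,\dots,K\}$. Its neighborhood is the set of rows
\[
N(w)=\{i:\ \ell_{i,j}\le w_j\ell_i\text{ for some }j\}.
\]
A set $S$ of at most $2n_0$ columns is \emph{defective} if it is the support of a weight $w$ with $|N(w)|\le\norm w_1/22$.

\begin{lemma}\label{l:defect}
A given set $S$ is defective with probability at most $K^{|S|}e^{-H|S|/88}$.
\end{lemma}

\begin{proof}
Fix a weight $w$ with support $S$, where $|S|\le 2n_0$. Then $\norm w_1\le n$, and \eqref{eq:spectral} gives $\norm{Aw}_2^2\le(1+\lambda^2K)\norm w_1\le2\norm w_1$.

Row $i$ belongs to $N(w)$ if $\ell_i>1$ and $\ell_{i,j}\le w_j$ for some $j\in S$. The probability of this is
\[
\frac1e\Big(1-\exp\Big(-\sum_{j\in S}a_{i,j}(w_j-1)\Big)\Big)\ge\frac1e\Big(\frac{(Aw)_i}2-\frac{(Aw)_i^2}8\Big).
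\]
Summing over $i$, we get $\E|N(w)|\ge\norm w_1/11$. The rows are independent, so Chernoff's inequality gives
\[
\P\big(|N(w)|\le\norm w_1/22\big)\le e^{-\norm w_1/88}\le e^{-H|S|/88}.
\]
There are at most $K^{|S|}$ weights with support $S$.
\end{proof}

Call two columns \emph{adjacent} if some row has non-zero entries in both. This defines a graph of degree at most $d^2$, to which connectedness refers below.

\begin{lemma}\label{l:prune}
With probability at least $1-Ce^{-cn}$ there is a set $B$ of at most $n_0$ columns such that
\begin{enumerate}
\item every connected component of $B$ is defective;
\item every weight $w$ supported on at most $n_0$ columns outside $B$ satisfies
\[
|\{i\in N(w):\varphi(i)\notin B\}|\ge\norm w_1/50.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{l:defect} and \eqref{eq:parameters}, a defective set with cardinality in $(n_0,2n_0]$ exists with probability at most
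\[
\sum_{k>n_0}(2eK)^kK^ke^{-Hk/88}\le2e^{-Hn_0/100}=2e^{-n/(200L)}.
\]
Assume that there is no such set.

Start with $B=\emptyset$. As long as some weight violates (2), add its support to $B$. We may always choose this support to be connected, since both sides of the inequality in (2) are additive over the components of the support.

At any stage, let $w^*$ be the sum of the weights used so far. It is a weight with support $B$. Let $S$ be a union of components of $B$, and let $w$ be the restriction of $w^*$ to $S$. Then $w$ is the sum of some of the weights used. If $i\in N(w)$ and $\varphi(i)\in B$, then $\varphi(i)$ is equal or adjacent to a column of $S$, so $\varphi(i)\in S$. Every other row of $N(w)$ was counted on the left side of one of the violated inequalities. Hence
\[
|N(w)|\le|S|+\frac{\norm w_1}{50}\le\Big(\frac1H+\frac1{50}\Big)\norm w_1\le\frac{\norm w_1}{22}.
\]
Thus $S$ is defective whenever $|S|\le2n_0$.

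Each step adds at most $n_0$ columns. If $|B|$ ever exceeded $n_0$, then at the first such moment $B$ would be a defective set with cardinality in $(n_0,2n_0]$. So the process stops with $|B|\le n_0$, and both properties hold.
\end{proof}

In the next two subsections we work on the events of Lemmas \ref{l:bulk} and \ref{l:prune}, and $(x,y)$ is any dual pair satisfying \eqref{eq:bulk}.

\subsection{Columns outside $B$}

\begin{lemma}\label{l:good}
We have $\sum_{j\notin B}y_j^\alpha\le Cn$.
\end{lemma}

\begin{proof}
Fix $t\ge10L$. Put $w_j=\min(\lfloor y_j/t\rfloor,K)$ if $j\notin B$ and $y_j\ge Ht$, and $w_j=0$ otherwise. Since $Ht\ge\tau$, \eqref{eq:bulk} shows that $w$ has at most $5n/\tau=n_0$ non-zero coordinates. By \eqref{eq:forcing}, $y_{\varphi(i)}\ge t$ for all $i\in N(w)$. Lemma \ref{l:prune}(2) then yields
\[
|\{j\notin B:y_j\ge t\}|\ge\frac{\norm w_1}{50}\ge\frac1{100}\sum_{j\notin B}\frac{y_j}t\,\mathbf 1_{\{Ht\le y_j\le Kt\}}.
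\]
Multiply by $t^{\alpha-1}$ and integrate over $t\ge10L$. If $y_j\ge L\tau$, the whole interval $[y_j/K,y_j/H]$ lies in the range of integration, and
\[
\int_{y_j/K}^{y_j/H}t^{\alpha-2}\,dt\ge(y_j/K)^{\alpha-1}\log L\ge y_j^{\alpha-1}\frac{\log L}e.
\]
Since $\log L\ge200e$, we obtain
\[
\sum_{j\notin B}y_j^\alpha\ge2\sum_{j\notin B,\ y_j\ge L\tau}y_j^\alpha.
\]
Consequently, by \eqref{eq:bulk},
\[
\sum_{j\notin B}y_j^\alpha\le2\sum_{y_j<L\tau}y_j^\alpha\le2(L\tau)^{\alpha-1}L\sum_j\min(y_j,\tau)\le Cn.\qedhere
\]
\end{proof}

\subsection{Columns in $B$}

Call an entry \emph{heavy} if $a_{i,j}\ge1/(2d)$, and put
\[
\rho_i=1+\frac{2d}{\ell_i}\sum_{j:\,a_{i,j}>0}\xi_{i,j}.
\]
By \eqref{eq:forcing},
\begin{equation}\label{eq:arc}
y_j\le\rho_i\,y_{\varphi(i)}\qquad\text{whenever $a_{i,j}$ is heavy}.
\end{equation}
The $\rho_i$ are independent. H\"older's inequality with exponents $3$ and $3/2$ gives $\E\rho_i^{1/2}\le Cd$, which is at most $d^2$ if $d_0$ is large. For a set $S$ of columns, let
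\[
\Lambda(S)=\max_U\prod_{i\in U}\rho_i^{1/D},
\]
where $U$ runs over the sets of at most $|S|+D$ rows, each of which has a non-zero entry in a column of $S$.

\begin{lemma}\label{l:escape}
Let $S$ be a component of $B$, and let $j\in S$. Then $y_j\le\Lambda(S)y_k$ for some column $k\notin B$ adjacent to $S$.
\end{lemma}

\begin{proof}
Let $S'\subset S$ be non-empty, and let $F$ be the set of rows having a heavy entry in a column of $S'$. Heavy entries carry at least half of each column sum. By \eqref{eq:spectral},
\[
|S'|/2\le\mathbf 1_F^TA\mathbf 1_{S'}\le\sqrt{|F|}\,\norm{A\mathbf 1_{S'}}_2\le\sqrt{|F||S'|/K}.
\]
Hence $|F|\ge K|S'|/4\ge|S'|+D$.

Draw an arc from column $j'$ to column $\varphi(i)$ for every heavy entry $a_{i,j'}$. We claim that there are $D$ paths from $j$ to the complement of $S$ which are disjoint except for $j$. If not, Menger's theorem provides a set $V$ of fewer than $D$ columns, $j\notin V$, which meets every path from $j$ to the complement of $S$. Let $S'\subset S$ be the set of columns reachable from $j$ while avoiding $V$. Then $\varphi(F)\subset S'\cup V$, contradicting $|F|\ge|S'|+D$.

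Stop each of the $D$ paths at its first column outside $S$. This column is adjacent to $S$, and so is not in $B$. All arcs of the paths have distinct heads. They therefore use distinct rows, at most $|S|+D$ in total. Along one of the paths, the product of the $\rho_i$ is thus at most $\Lambda(S)$. Apply \eqref{eq:arc} along that path.
\end{proof}

Summing Lemma \ref{l:escape} over $j\in B$, we get
\begin{equation}\label{eq:bad}
\sum_{j\in B}y_j\le\sum_{k\notin B}\theta_ky_k,\qquad
\theta_k=\sum_S|S|\,\Lambda(S)\,\mathbf 1_{\{S\text{ is defective}\}},
\end{equation}
where the last sum is over all connected sets $S$ adjacent to $k$.

\begin{lemma}\label{l:moment}
For every $k$, $\E\theta_k^q\le1$.
\end{lemma}

\begin{proof}
Let $|S|=l$. At most $dl$ rows meet $S$, and $2q/D=1/2$. Hence
\[
\E\Lambda(S)^{2q}\le\sum_Ud^{2|U|}\le d^{3(l+D)}(1+1/d)^{dl}\le d^{4(l+D)}.
\]
It follows that $\norm{\Lambda(S)}_{L^{2q}}\le d^{2l/q+8}\le d^{10l}$. By Lemma \ref{l:defect} and \eqref{eq:parameters}, $S$ is defective with probability at most $e^{-Hl/100}$. The number of connected sets of cardinality $l$ adjacent to $k$ is at most $d^2(ed^2)^l\le d^{5l}$. The Minkowski and Cauchy--Schwarz inequalities, and \eqref{eq:parameters} again, give
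\[
\norm{\theta_k}_{L^q}\le\sum_{l\ge1}l\,d^{15l}e^{-Hl/(200q)}\le\sum_{l\ge1}l\,d^{-2l}\le1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:dual}]
Put $\theta=(n^{-1}\sum_k\theta_k^q)^{1/q}$. By Lemma \ref{l:moment}, $\E\theta^2\le1$. The exponents $\alpha$ and $q$ are conjugate, so \eqref{eq:bad}, Lemma \ref{l:good} and H\"older's inequality imply
\[
\norm y_1\le\sum_{k\notin B}(1+\theta_k)y_k\le Cn(1+\theta).
\]
The same argument applied to $A^T$ gives $\norm x_1\le Cn(1+\theta')$, where $\E(\theta')^2\le1$. Let $\mathcal G$ be the intersection of the event of Lemma \ref{l:bulk} with the events of Lemma \ref{l:prune} for $A$ and for $A^T$. The product $\norm x_1\norm y_1$ is invariant under rescaling, so the theorem holds with $\Theta=C(1+\theta)(1+\theta')$.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Singular value bounds}

\begin{proof}[Proof of Theorem \ref{th:expander}]
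A doubly stochastic matrix has positive permanent, so Theorem \ref{th:general} applies. By Theorem \ref{th:dual}, $\Xi\le\Theta n^2$ on $\mathcal G$. Therefore
\begin{align*}
\P(s_n\le t/n)&\le et^2\,\E\Theta+e\,\P(\mathcal G^c),\\
\E|\{k:s_k\le t\}|&\le2ent\sqrt{\E\Theta}+2n\,\P(\mathcal G^c).
\end{align*}
This proves \eqref{eq:smallest} and \eqref{eq:wegner}.

To prove \eqref{eq:deloc}, note that $\mper(X)\le\prod_i\ell_i^{-1}$ and $\E\ell_i^{-1/2}=\sqrt\pi$. By Markov's inequality, $\mper(X)\le e^{4n}$ with probability at least $1-e^{-n}$. Suppose that this bound and $\mathcal G$ both hold. By \eqref{eq:dual} and the inequality of arithmetic and geometric means, every dual pair satisfies
\begin{equation}\label{eq:amgm}
\frac{\norm y_1/n}{\prod_jy_j^{1/n}}\le\frac{\norm x_1\norm y_1}{n^2}\mper(X)^{1/n}\le e^4\Theta.
\end{equation}

Now let $\eta\to0$ along a sequence, and let $(\mu,r)$ be the solution of \eqref{eq:constraints} for the profile $A/\eta^2$. For small $\eta$ the optimal matching is perfect. By Lemma \ref{l:tight}, $(\mu,r/\eta^2)$ is then a dual pair for $A$. By \eqref{eq:scaling},
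\[
r_j/\eta^2=Z_\eta^{(j)}/(\eta Z_\eta)\to R_j.
\]
Passing to the limit in \eqref{eq:amgm}, we get $n^{-1}\sum_jR_j\le e^4\Theta\prod_jR_j^{1/n}$. Theorem \ref{th:cramer} and Markov's inequality for $\Theta$ now give \eqref{eq:deloc}.
\end{proof}

\subsection{Permanent estimates}

\begin{proof}[Proof of Corollary \ref{cor:estimator}]
For $m=n$, \eqref{eq:induction} and \eqref{eq:scaling} give
\[
\E\log\det(\eta^2I+W^*W)=\E\log Z_\eta-2\gamma n.
\]
As $\eta$ decreases to $0$, the integrands decrease to $\log|\det W|^2$ and $\log\mper(X)$. The identity follows by monotone convergence.

Both logarithms are square integrable. For the determinant, this holds because $\det W$ is a non-zero polynomial in Gaussian variables. Condition on all rows but one. Then $|\det W|^2$ is a constant multiple of an exponential variable, and by \eqref{eq:maxstable} so is $1/\mper(X)$. Each conditional variance of the logarithm therefore equals $\pi^2/6$, and the Efron--Stein inequality gives the variance bounds.
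\end{proof}

\subsection{The constant profile}

The correspondence can also be read in the opposite direction. If all $a_{i,j}$ equal $1$, then $|\det W|^2$ is a product of independent Gamma variables with parameters $1,\dots,n$. Hence
\[
\E\log|\det W|^2=n\sum_{k=1}^n\frac1k-n-\gamma n.
\]
The variables $-\log\xi_{i,j}$ have the standard Gumbel law. Corollary \ref{cor:estimator} thus evaluates the assignment problem with Gumbel weights for every $n$:
\[
\E\max_{\varphi\in\mathcal S_n}\sum_{i=1}^n\big(-\log\xi_{i,\varphi(i)}\big)=n\Big(\sum_{k=1}^n\frac1k-1+\gamma\Big).
\]

\end{document}
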